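\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\case}[1]{\medskip\noindent{\bf Case #1.}\nopagebreak}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}\nopagebreak}

\begin{document}

\title{Conjugacy in free-by-cyclic and hyperbolic-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every free-by-cyclic group has at most linear conjugator length, and that its
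conjugacy problem and conjugacy search problem can be solved in polynomial time, with a degree
that does not depend on the group. This answers questions of Bridson, Riley and Sale. We also obtain
a linear bound and polynomial-time solutions for the mapping torus of any automorphism of a
torsion-free hyperbolic group.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification:} 20F65, 20F10, 20F67, 20E08\\
\emph{Key words and phrases:} free-by-cyclic groups, hyperbolic-by-cyclic groups, conjugacy
problem, conjugator length
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite generating set for a group $G$. A \emph{conjugator} from a word $u$ to a word $v$ is a
word $w$ with $uw=wv$ in $G$; when there is one we write $u\sim v$. To solve the \emph{conjugacy
problem} is to decide whether $u\sim v$, and to solve the \emph{conjugacy search problem} is to
produce a conjugator whenever one exists. The \emph{conjugator length function} measures how long
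the answer has to be: $\CL_G(n)$ is the maximum, over all $u\sim v$ of total length at most $n$, of
the length of a shortest conjugator. We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+C$ for some constant
$C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the choice of generators does not affect
$\CL_G$. The survey \cite{BRS2} describes what is known about this function.

Our subject is the mapping torus
\[
G \ = \ H\rtimes_\varphi\Z \ = \ \langle H,t \mid t^{-1}ht=\varphi(h) \text{ for } h\in H\rangle
\]
of an automorphism $\varphi$ of a torsion-free hyperbolic group $H$. The case of most interest is
that of \emph{free-by-cyclic} groups, in which $H$ is free of finite rank. We prove two theorems.

\begin{theorem}\label{t:CL}
Let $H$ be a torsion-free hyperbolic group, for example a free group of finite rank, and let
$\varphi\in\Aut(H)$. Then $G=H\rtimes_\varphi\Z$ satisfies $\CL_G(n)\simeq n$, unless $G$ is $\Z$ or
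$\Z^2$, in which case $\CL_G=0$.
\end{theorem}

\begin{theorem}\label{t:CP}
For every such $G$, the conjugacy problem and the conjugacy search problem can be solved in time
polynomial in the length of the input. There is an absolute constant $d$ such that the time is
$O(n^d)$ whenever $H$ is free.
\end{theorem}

When $\varphi$ is polynomially growing, our algorithm returns a conjugator of linear length.
The theorems also apply to free kernels of infinite rank, and to two classical problems about
automorphisms.

\begin{corollary}\label{c:infinite}
If a finitely generated group $G$ maps onto $\Z$ with a free kernel of any rank, then
$\CL_G(n)\preceq n$, and the conjugacy and conjugacy search problems for $G$ can be solved in
time $O(n^d)$.
\end{corollary}

\begin{corollary}\label{c:twisted}
Fix an automorphism $\varphi$ of a torsion-free hyperbolic group $H$. Given $g,h\in H$, one can
decide in polynomial time whether $\varphi(x)^{-1}gx=h$ for some $x\in H$, and whether
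$\varphi^k(g)$ is conjugate to $h$ in $H$ for some $k\in\Z$. If there is such a $k$, then there is
one with $|k|$ at most a constant times $|g|_H+|h|_H$.
\end{corollary}

The conjugacy problem in free-by-cyclic groups was solved in \cite{BMMV} and \cite{BG}, without
useful bounds on complexity. Bridson, Riley and Sale \cite{BRS1} proved the linear bound and gave
polynomial-time solutions for the family defined by $a_1\mapsto a_1$ and $a_i\mapsto a_ia_{i-1}$
for $2\le i\le m$. They suggested that both results should hold for all free-by-cyclic groups, and
the question about conjugator length is Open Problem~4.16 of \cite{BRS2}. Theorems~\ref{t:CL} and
\ref{t:CP} confirm both expectations. Linear bounds were already known for hyperbolic groups
\cite{Lys}, and Gillis \cite{Gil} recently obtained them for iterated cyclic amalgams of free groups.

Less was known when $H$ is not free. If $H$ is a surface group, then $G$ is a 3-manifold group; for
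non-geometric 3-manifolds, Behrstock and Dru\c{t}u \cite{BD} gave a quadratic bound. Martino
\cite{Mar}, building on work of Pr\'eaux \cite{Pre}, solved the conjugacy problem in $G$ when $H$ is
one-ended, and announced a plan to treat all torsion-free hyperbolic $H$. We know of no earlier
proof of decidability in that generality.

Our proofs begin, as proposed in \cite{BRS1}, by using relative hyperbolicity to reduce to
polynomially growing $\varphi$. The group $G$ can then be built by repeatedly amalgamating along
virtually abelian subgroups. For free $H$ this is the cyclic hierarchy used by Macura \cite{Mac} and
Hagen \cite{Hag}; for one-ended $H$ it comes from the JSJ decomposition, as in \cite{DK,Mar}. The last
section of \cite{BRS1} outlines an algorithm for their family based on such a hierarchy and Collins'
Lemma. It also announces a sequel, which we have not seen, that is to extract a linear bound from
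that approach and treat a wider class of free-by-cyclic groups.

The difficulty with an induction of this kind is that it produces conjugators containing an
element of an edge group, and the conjugator length functions of the vertex groups do not
control that element. Pr\'eaux and Martino locate it by solving double coset problems in the vertex
groups. Our main new ingredient is a linear estimate for double cosets of abelian subgroups, which we
call \emph{tameness}, and a proof that it passes from the vertex groups to the whole group. This
estimate is made in the word metric of $G$, so we never need to analyse the distortion of $H$ or the
cancellation that occurs when $\varphi$ is iterated.

\section{Reduction to polynomial growth and to double cosets}\label{s:reduction}

Since we shall pass to subgroups, it helps to have intrinsic terminology. A \emph{suspension} is a
group $G$ with a non-zero homomorphism $\chi:G\to\Z$, the \emph{height}, whose kernel $H$, the
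\emph{fibre}, is torsion-free and hyperbolic. The fibre may be trivial or cyclic. Choosing $t$ of
least positive height identifies $G$ with $H\rtimes_\varphi\Z$. Note that $G$ is torsion-free and that
all commutators lie in $H$. A \emph{sub-suspension} is a subgroup $P$ such that $\chi(P)\neq0$ and
$P\cap H$ is quasiconvex in $H$. It is a suspension with height $\chi|_P$.

Let $\|h\|_H$ be the least length of an $H$-conjugate of $h\in H$. We say that $h$ \emph{grows
polynomially} if $\|\varphi^k(h)\|_H$ is bounded by a polynomial in $k\ge0$. If every $h\in H$ does,
we call $\varphi$ and $G$ \emph{polynomially growing}.

\begin{lemma}\label{l:inherit}
If $P$ is a sub-suspension of $G$ and all elements of $P\cap H$ grow polynomially under $\varphi$,
then $P$ is a polynomially growing suspension.
\end{lemma}

\begin{proof}
In a hyperbolic group, $\|h\|$ differs by a bounded amount from $\lim_k|h^k|/k$
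\cite[Chapter~10]{CDP}. As $P\cap H$ is undistorted in $H$, it follows that $\|\cdot\|_{P\cap H}$ is
bounded by an affine function of $\|\cdot\|_H$. The automorphism defining $P$ is the restriction of a
positive power of $\varphi$ composed with an inner automorphism of $H$.
\end{proof}

We use the following results on relative hyperbolicity.

\begin{thm}\label{t:relhyp}
\leavevmode
\begin{enumerate}[\rm(1)]
\item \emph{(Dahmani--Krishna \cite[Theorems 1.1 and 1.2]{DK}; for free $H$, see
\cite{GaL,Gho,DL}.)} A suspension $G$ is hyperbolic relative to a finite family of sub-suspensions
$P_i$ such that all elements of $P_i\cap H$ grow polynomially. The family may be empty or may
be $\{G\}$.
\item \emph{(Antol\'in--Sale \cite{AS}; Lysenok \cite{Lys} for the empty family.)} If a finitely
generated group $G$ is hyperbolic relative to a finite family $\{P_i\}$, then
$\CL_G(n)\preceq n+\sum_i\CL_{P_i}(n)$.
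\item \emph{(Bumagin \cite[Theorem 1.5 and the estimate following it]{Bum}.)} If, in addition, the
word, conjugacy and conjugacy search problems in each $P_i$ can be solved in time $O(n^c)$, where
$c\geq 1$, then the conjugacy and conjugacy search problems in $G$ can be solved in time
$O(n^{c+3})$.
\end{enumerate}
\end{thm}

So our task is to understand polynomially growing suspensions. We do this by an induction that
carries along the following additional property.

\begin{defn}\label{d:tame}
A subgroup $A$ of a suspension $G$ is \emph{flat} if $\chi(A)\neq0$ and $A\cap H$ is cyclic or
trivial. We call $G$ \emph{tame} if every pair $(A,B)$ of abelian flat subgroups satisfies:
\begin{enumerate}
\item[(T1)] only finitely many subgroups $A\cap gBg^{-1}$ occur as $g$ ranges over $G$;
\item[(T2)] there is a constant $C=C(A,B)$ such that, for all $g\in G$, each $h\in AgB$ can be written
as $h=agb$ with $a\in A$, $b\in B$ and $|a|_G+|b|_G\le C(|g|_G+|h|_G+1)$.
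\end{enumerate}
\end{defn}

For example, when $A=B=\langle t\rangle$ and $g,h\in H$, condition (T2) says that if
$\varphi^k(g)=h$ for some $k$, then this holds for some $k$ that is linearly bounded by the lengths of
$g$ and $h$ \emph{in $G$}.

The argument is arranged as follows. Section~\ref{s:prelim} collects facts about flat subgroups. In
Section~\ref{s:split} we decompose a polynomially growing suspension by successive splittings over
flat subgroups. The groups that remain at the end are treated in Section~\ref{s:periodic}.
Section~\ref{s:tame} shows that tameness passes through each splitting, and Section~\ref{s:conj} uses
it to find short conjugators. The theorems are proved in Sections~\ref{s:CL} and \ref{s:alg}, and the
corollaries in Section~\ref{s:last}.

\section{Preliminaries: conventions, flat subgroups, and the word problem}\label{s:prelim}

\subsection{Conventions}
We write $\ell(w)$ for the length of a word, $|g|=|g|_G$ for word length in $G$, and
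$d(x,y)=|x^{-1}y|$. Constants, including those implicit in $O(\cdot)$ and in the word `bounded', may
depend on the group, a splitting, generating sets and a pair $(A,B)$. They never depend on the
elements or words under consideration. Algorithms run on a random access machine, and any finite
data associated with the group are built into them.

When verifying (T2) we always put $n=|g|+|h|+1$. Since $h=agb$, it is enough to bound one of $|a|$
and $|b|$ by $O(n)$. When verifying (T1) we use the fact that a subgroup of a finitely generated
abelian group has finite index in only finitely many subgroups.

\subsection{Flat subgroups}
A flat subgroup $A$ is either infinite cyclic (\emph{rank one}) or isomorphic to $\Z^2$ or the Klein
bottle group (\emph{rank two}). Let $A^+$ be the centralizer of $A\cap H$ in $A$. It is a free
abelian flat subgroup of index at most two.

Each non-trivial element of $H$ lies in a unique maximal cyclic subgroup of $H$, and that subgroup is
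its own normalizer in $H$. If $A$ has rank two, let $Z$ be the maximal cyclic subgroup containing
$A\cap H$ and let $\widehat A$ be the normalizer of $Z$ in $G$. Then $A\le\widehat A$ and
$\widehat A\cap H=Z$. So $\widehat A$ is flat, contains $A$ with finite index, and is its own
normalizer in $G$.

\begin{lemma}\label{l:flat}
Let $A$ and $B$ be flat subgroups of a suspension $G$.
\begin{enumerate}[\rm(1)]
\item If $A\cap B\cap H\neq1$, then $\widehat A=\widehat B$. In all cases $A\cap B$ is trivial or flat.
\item $A$ is undistorted in $G$, and hence so are its subgroups.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $A\cap B\cap H\ne1$, then $A$ and $B$ determine the same $Z$, so $A\cap B$ has finite index in
$\widehat A=\widehat B$. Otherwise $\chi$ is injective on $A\cap B$.

(2) In rank one this holds because $\chi$ is Lipschitz. In rank two we use a retraction due to Mitra
\cite{Mit}. Write $A^+=\langle c\rangle\times\langle z\rangle$ with $c\in H$. Nearest-point projection
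$\rho:H\to\langle c\rangle$ is Lipschitz, and it commutes, up to bounded error, with any given
quasi-isometry of $H$ that preserves $\langle c\rangle$. Conjugation by $z$ is such a quasi-isometry
and fixes $c$, so $\rho(z^{\mp1}hz^{\pm1})$ is at bounded distance from $\rho(h)$. Therefore
$z^kh\mapsto z^k\rho(h)$ is a Lipschitz retraction of the finite-index subgroup $\langle H,z\rangle$
of $G$ onto $A^+$.
\end{proof}

In particular, fix a generator $c$ of $A\cap H$ and an element $s\in A$ of least positive height. Then
the elements of $A$ of length $O(n)$ in $G$ are among the $O(n^2)$ elements $c^is^j$ with
$|i|,|j|=O(n)$.

\begin{lemma}\label{l:inflat}
Let $A$ and $B$ be abelian flat subgroups. Suppose $A$ and $g_0Bg_0^{-1}$ lie in a flat subgroup $S$.
Then {\rm(T1)} and {\rm(T2)} hold as $g$ ranges over $Sg_0$.
\end{lemma}

\begin{proof}
Replacing $B$, $g$, $h$ by $g_0Bg_0^{-1}$, $gg_0^{-1}$, $hg_0^{-1}$, we may assume $g_0=1$. Put
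$A'=A\cap S^+$ and $B'=B\cap S^+$. As $g$ ranges over $S$, the subgroup $gB'g^{-1}$ takes at most two
values. The index of $A'\cap gB'g^{-1}$ in $A\cap gBg^{-1}$ is at most two, and (T1) follows.

For (T2), write $h=a_1a'gb'b_1$, where $a'\in A'$, $b'\in B'$, and $a_1,b_1$ come from fixed
transversals. Then $a_1^{-1}hb_1^{-1}g^{-1}$ is an element of length $O(n)$ in the abelian group
$A'\cdot gB'g^{-1}\le S^+$. By Lemma~\ref{l:flat}(2) it is a product of $O(n)$ generators of $A'$ and
$gB'g^{-1}$. Collecting terms gives a new choice of $a'$ and $b'$ with $|a'|=O(n)$.
\end{proof}

\begin{lemma}\label{l:classes}
Let $E$ be a flat subgroup of a tame suspension $G$. For each $u\in G$, the elements of $E$ that are
conjugate to $u$ in $G$ form a bounded number of $E$-conjugacy classes, and each of these classes
contains an element of length $O(|u|)$.
\end{lemma}

\begin{proof}
Let $A=E^+$. If $E\neq A$, then $E=\langle c,s\mid s^{-1}cs=c^{-1}\rangle$, and each element of
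$E\smallsetminus A$ is $E$-conjugate to $s^k$ or $cs^k$ with $k$ odd. For conjugates of $u$ we have
$k=\chi(u)/\chi(s)$, so the lemma holds for these elements.

Suppose $y\in A$ is conjugate to $u$. With respect to a basis of $A$, Lemma~\ref{l:flat}(2) gives
\[
|y|_A \ = \ \lim_k |y^k|_A/k \ \le \ C\lim_k|y^k|_G/k \ = \ C\lim_k|u^k|_G/k \ \le \ C|u|.
\]
Any other conjugate $y'=gyg^{-1}$ in $A$ lies in $D=A\cap gAg^{-1}$. If $D\cap H=1$, then $y'$ is the
only element of $D$ of height $\chi(u)$, and by (T1) the number of possibilities for $D$ is bounded.
If $D\cap H\neq1$, then $g$ normalizes $\widehat A$ by Lemma~\ref{l:flat}(1), so $g\in\widehat A$. At
most $[\widehat A:A]$ elements $y'$ arise in this way.
\end{proof}

\subsection{The word problem}
The argument for the next lemma is Schleimer's \cite{Sch}.

\begin{lemma}\label{l:WP}
The word problem in a suspension can be solved in time $O(n^\omega)$ for some $\omega\ge1$. A single
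value of $\omega$ serves for all suspensions with free fibre.
\end{lemma}

\begin{proof}
A word of length $n$ and height zero equals a product of at most $n$ elements $\varphi^k(x)$, where
$|k|\le n$ and $x$ is a generator of $H$ or its inverse. Each $\varphi^{k\pm1}(x)$ is a product of
boundedly many elements $\varphi^k(x')$. So the product is described by a straight-line program with
$O(n)$ rules. Whether a straight-line program represents the identity in a fixed hyperbolic group
can be decided in polynomial time \cite{HLS}. If $H$ is free, we embed it in the free group of rank two
and use one algorithm for that group \cite{Loh}.
\end{proof}

\section{Splittings and distortion}\label{s:split}

A \emph{flat splitting} of a suspension $G$ is a cocompact action, without inversions, on a
simplicial tree $T$ that has at least one edge and has flat edge stabilizers. We do not require the
action to be minimal. Each $G$-orbit of edges is a finite union of $H$-orbits, because edge
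stabilizers have non-zero image under $\chi$. Thus $H$ acts cocompactly with cyclic or trivial edge
stabilizers, and its vertex stabilizers are quasiconvex \cite[Proposition~1.2]{Bow}. So the vertex
stabilizers $G_p$ are sub-suspensions.

Conversely, if $G$ acts on a tree without inversions, and $H$ acts cocompactly with cyclic or
trivial edge stabilizers, then the edge stabilizers in $G$ are flat.

\subsection{The hierarchy}
Call a suspension \emph{periodic} if it has a central element of non-zero height. This is clearly so
if $H$ is trivial or cyclic. It is also so if $H$ is non-elementary and $\varphi$ has finite order in
$\Out(H)$. Indeed, some $z$ of non-zero height then centralizes $H$, and every commutator $[z,g]$ lies
in the centre of $H$, which is trivial.

Periodic suspensions have \emph{depth $0$}. A suspension has \emph{depth at most $k+1$} if it has
depth at most $k$ or has a flat splitting whose vertex groups have depth at most $k$.

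\begin{prop}\label{p:hierarchy}
Every polynomially growing suspension has finite depth. If its fibre is free, then only splittings
with cyclic edge groups are needed.
\end{prop}

\begin{proof}
First suppose that $H$ is a non-trivial free product. We claim that $G$ has a splitting over cyclic
flat subgroups in which the fibre of each vertex group is a proper free factor of $H$.

Choose a maximal proper $\varphi$-invariant free factor system containing the Grushko system. By the
train track theorem of Francaviglia and Martino \cite[Theorem~8.24]{FM}, which extends that of
Bestvina and Handel \cite{BH}, there are a non-trivial cocompact $H$-tree $T$ with trivial edge
stabilizers and a map $\tau:T\to T$ with the following properties. It satisfies
$\tau(hx)=\varphi(h)\tau(x)$, it takes vertices to vertices, all its iterates are injective on each edge,
and its transition matrix is irreducible.

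If this matrix is not a permutation matrix, then the length of $\tau^j(e)$ grows exponentially for
every edge $e$. So some segment $\tau^k(e)$ crosses two distinct oriented edges $e'$ and $he'$ in the
same direction. Then $\tau^{j+k}(e)$ crosses $\tau^j(e')$ and $\varphi^j(h)\tau^j(e')$ in the same
direction, so the translation length of $\varphi^j(h)$ is at least the length of $\tau^j(e')$.
Translation length is at most a constant times $\|\cdot\|_H$, and this contradicts polynomial growth.

Hence $\tau$ takes edges to edges and permutes their orbits. As edge stabilizers are trivial, $\tau$ is
bijective on edges and so is an automorphism of $T$. Letting $t^{-1}$ act as $\tau$, and subdividing to
remove inversions, proves the claim.

The vertex groups are polynomially growing by Lemma~\ref{l:inherit}, and their fibres need fewer
generators than $H$ by Grushko's theorem. Induction now proves the proposition for free fibres, and
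reduces the general case to that of one-ended $H$.

So suppose $H$ is one-ended. We use its canonical JSJ tree; see \cite{Bow} and
\cite[\S3.3, Theorem~3.9, \S4.1]{GL2}. This is a cocompact $H$-tree with cyclic edge stabilizers.
It is invariant under $\Aut(H)$, so $G$ acts on it. If it is not a point, then each vertex stabilizer in
$H$ is cyclic, or is the fundamental group of a compact surface with non-empty boundary, or is rigid. In
the rigid case, the automorphisms of $H$ that preserve it induce a finite group of outer automorphisms
of it. Thus each vertex group of $G$ has free fibre or is periodic, and $G$ has finite depth.

If the tree is a point, then either $\Out(H)$ is finite, so that $G$ is periodic, or $H$ is a closed
surface group. In the latter case we apply the Nielsen--Thurston classification (\cite{Thu}, and
\cite{Wu} for non-orientable surfaces). Polynomial growth rules out pseudo-Anosov classes. So either
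$G$ is periodic or $\varphi$ preserves the isotopy class of a non-empty system of disjoint essential
simple closed curves. Replace each one-sided curve by the boundary of a M\"obius band around it. After
subdivision, the dual tree is a flat splitting of $G$ whose vertex groups have free fibres.
\end{proof}

\subsection{Cylinders}
For the rest of this section, fix a flat splitting $T$ of $G$. Adapting the terminology of
\cite{GL1}, we define the \emph{cylinder} $Y_e$ of an edge $e$ as follows. If $G_e$ has rank one,
then $Y_e=\{e\}$. Otherwise $Y_e$ is the set of edges $e'$ such that $G_{e'}$ has rank two and
$\widehat{G_{e'}}=\widehat{G_e}$.

\begin{lemma}\label{l:acyl}
There is an integer $K$ such that every cylinder has fewer than $K$ edges. No non-trivial element of
$H$ fixes $K$ distinct edges.
\end{lemma}

\begin{proof}
Suppose $G_e$ has rank two and $e',ge'\in Y_e$. Then $g$ normalizes $\widehat{G_{e'}}$ and so belongs
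to it. Hence the orbit of $e'$ contributes at most $[\widehat{G_{e'}}:G_{e'}]$ edges to $Y_e$. There are
finitely many orbits, which gives $K$. The edges fixed by a non-trivial element of $H$ lie in one
cylinder, by Lemma~\ref{l:flat}(1).
\end{proof}

\subsection{Tools for handling the vertex groups}
Fix a vertex $o$. Choose a finite subtree $\Omega$ that contains $o$, contains $x^{\pm1}o$ for each
generator $x$ of $G$, and contains an edge from each orbit. For a vertex or edge $\sigma$ of $T$, put
\[
X_\sigma \ = \ \{g\in G \mid \sigma\subseteq g\Omega\}.
\]
Then $X_{g\sigma}=gX_\sigma$, and $G_\sigma\subseteq X_\sigma$ if $\sigma\subseteq\Omega$. Put
$A_p=G_p$ for a vertex $p$, and $A_e=G_e^+$ for an edge $e$. For $\sigma\subseteq\Omega$, the elements
$g$ with $g\sigma\subseteq\Omega$ form finitely many left cosets of $A_\sigma$. Let $R$ be a finite set
containing $1$ and a representative of each of these cosets, for every $\sigma\subseteq\Omega$. Two
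properties follow.

\begin{enumerate}
\item[(X1)] If $x,x'\in X_\sigma$, then $x^{-1}x'r\in A_{x^{-1}\sigma}$ for some $r\in R$. In
particular, each $X_\sigma$ lies within finite distance of $A_\sigma$.
\item[(X2)] If $\sigma$ lies in the smallest subtree containing $g\Omega\cup g'\Omega$, then every
path from $g$ to $g'$ in the Cayley graph has a vertex in $X_\sigma$.
\end{enumerate}

For (X1), note that $x'^{-1}x$ takes $x^{-1}\sigma\subseteq\Omega$ into $\Omega$. For (X2), note that
the translates of $\Omega$ by the vertices of a path have connected union.

\begin{lemma}\label{l:rewrite}
For each vertex $p$ of $\Omega$, the subgroup $G_p$ is undistorted. Given a word $w$ of length $n$, one
can decide in time $O(n^{\omega+4})$ whether it represents an element of $G_p$ and, if so, rewrite it as a
word of length $O(n)$ in the generators of $G_p$.
\end{lemma}

\begin{proof}
Let $w_0,\dots,w_n$ be the prefixes of $w$, and suppose $w\in G_p$. For each $i$ with $w_i\in X_p$, use
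(X1) to choose $r_i\in R$ with $w_ir_i\in G_p$, taking $r_0=r_n=1$. Then $w$ is the product of the
elements
\[
y_{ij} \ = \ (w_ir_i)^{-1}w_jr_j \ \in \ G_p,
\]
where $i<j$ are consecutive among these indices.

If $j=i+1$, then $y_{ij}$ lies in a fixed finite set. Otherwise the subtree
$w_{i+1}\Omega\cup\dots\cup w_{j-1}\Omega$ avoids $p$ and meets both $w_i\Omega$ and $w_j\Omega$. Both of
these therefore contain the edge $e$ at $p$ that points towards that subtree. So $y_{ij}$ takes
$(w_jr_j)^{-1}e$ to $(w_ir_i)^{-1}e$, and these are two of the finitely many edges of $R^{-1}\Omega$ at
$p$. In either case, $y_{ij}$ lies in one of a fixed finite family of cosets $yG_{e'}\subseteq G_p$ of
edge stabilizers. Since $|y_{ij}|=O(j-i)$, Lemma~\ref{l:flat}(2) shows that $y_{ij}$ is represented by a
word $yc^ks^l$ of length $O(j-i)$ in the generators of $G_p$. Summing gives $|w|_{G_p}=O(n)$.

For the algorithm, form a directed graph on the pairs $(i,r)\in\{0,\dots,n\}\times R$. For $i<j$, compare
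$(w_ir)^{-1}w_jr'$ with each of the $O(n^2)$ words $yc^ks^l$ of length $O(n)$. If there is a match, join
$(i,r)$ to $(j,r')$ by an arc labelled by the shortest match. There is a directed path from $(0,1)$ to
$(n,1)$ if and only if $w\in G_p$, and we output the shortest label of such a path. This uses $O(n^4)$
instances of the word problem, each of length $O(n)$.
\end{proof}

\section{Solving the periodic case}\label{s:periodic}

\begin{prop}\label{p:periodic}
A periodic suspension $G$ is tame and satisfies $\CL_G(n)\preceq n$. There is a linear-time algorithm
that decides conjugacy in $G$ and returns a conjugator of linear length when there is one.
\end{prop}

\begin{proof}
Let $z$ be central with $\chi(z)\ne0$, and write $g\mapsto\bar g$ for the map to
$Q=G/\langle z\rangle$. The fibre embeds in $Q$ with finite index, so $Q$ is hyperbolic. The map
$g\mapsto(\bar g,\chi(g))$ embeds $G$ as a subgroup of finite index in $Q\times\Z$. Hence
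\begin{equation}\label{e:product}
|g| \ = \ O\bigl(|\bar g|_Q+|\chi(g)|\bigr).
\end{equation}
Also, as observed in \cite{Mar}, $uw=wv$ in $G$ if and only if $\chi(u)=\chi(v)$ and
$\bar u\bar w=\bar w\bar v$. In a hyperbolic group one can decide conjugacy and find a conjugator,
necessarily of linear length, in linear time \cite{EH,BuH}. Applying this to $Q$, generated by the
images of the generators of $G$, proves the assertions about conjugacy.

Now let $A$ and $B$ be abelian flat subgroups. Their images in $Q$ are finite or two-ended, and so are
quasiconvex. Let $\Sigma$ be the set of $g\in G$ for which $\bar A\cap\bar g\bar B\bar g^{-1}$ is infinite.

Suppose $g_0\in\Sigma$. The commensurator of $\bar A$ in $Q$ is two-ended; let $S$ be its preimage in $G$.
Then $S\cap H$ is torsion-free and virtually cyclic, so $S$ is flat. It contains $A$ and $g_0Bg_0^{-1}$,
and $\Sigma=Sg_0$. So Lemma~\ref{l:inflat} deals with all $g\in\Sigma$.

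Suppose $g\notin\Sigma$. Then $A\cap gBg^{-1}$ contains $A\cap B\cap\langle z\rangle$ with finite index,
which gives (T1). Let $h=agb$, and consider a geodesic quadrilateral in $Q$ with vertices
$1,\bar a,\bar a\bar g,\bar h$. Two opposite sides have length at most $n$, and the other two lie within
bounded distance of $\bar A$ and $\bar h\bar B$ respectively. Thus all but $O(n)$ of the vertices of
$[1,\bar a]$ are within bounded distance of both $\bar A$ and $\bar h\bar B$.

The number of vertices with this last property is bounded. Indeed, if $x,x'\in\bar A$ and
$xy,x'y\in\bar h\bar B$ for the same $y$, then $x'x^{-1}$ lies in the finite group
$\bar A\cap\bar h\bar B\bar h^{-1}=\bar A\cap\bar g\bar B\bar g^{-1}$, and hence in the torsion subgroup of
$\bar A$. We conclude that $|\bar a|_Q$ and $|\bar b|_Q$ are $O(n)$.

If $A\cap\langle z\rangle=1$, then $A$ maps isomorphically to an undistorted subgroup of $Q$, and so
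$|a|=O(n)$. Likewise $|b|=O(n)$ if $B\cap\langle z\rangle=1$. Otherwise $z^m\in A\cap B$ for some fixed
$m>0$. Replacing $(a,b)$ by $(az^{mk},z^{-mk}b)$ for suitable $k$ makes $\chi(a)$ bounded, and then
$|a|=O(n)$ by \eqref{e:product}.
\end{proof}

\section{The inductive structure of double cosets}\label{s:tame}

This section contains the main step of the argument.

\begin{prop}\label{p:tame}
If a suspension $G$ has a flat splitting whose vertex groups are tame, then $G$ is tame.
\end{prop}

We assume this hypothesis throughout the section, and begin with two consequences of it.

\begin{lemma}\label{l:local}
Let $e$ and $e'$ be edges with a common vertex, and let $n\ge1$. If $x,x'\in G$ both lie within distance
$n$ of each of $X_e$ and $X_{e'}$, then $d(yx,x')=O(n)$ for some $y\in A_e\cap A_{e'}$.
\end{lemma}

\begin{proof}
After a translation, the common vertex $p$ lies in $\Omega$. Write $e=kf$ and $e'=k'f'$, where
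$k,k'\in G_p$ and $f,f'$ belong to a fixed finite set of edges at $p$. By (X1) there are
$x_1,x_1'\in kA_f$ and $x_2,x_2'\in k'A_{f'}$ with $d(x,x_i)=O(n)$ and $d(x',x_i')=O(n)$ for $i=1,2$.

The elements $g=x_1^{-1}x_2$ and $h=x_1'^{-1}x_2'$ lie in $G_p$, and $h\in A_fgA_{f'}$. They have length
$O(n)$ in $G_p$ by Lemma~\ref{l:rewrite}. So (T2) in $G_p$ gives $h=agb$ with $a\in A_f$, $b\in A_{f'}$
and $|a|=O(n)$. Put
\[
y \ = \ x_1'ax_1^{-1} \ = \ x_2'b^{-1}x_2^{-1}.
\]
The first expression shows that $y\in A_e$ and the second that $y\in A_{e'}$. Finally,
$d(yx_1,x_1')=|a|=O(n)$.
\end{proof}

For an edge $e$, let $\J_e$ be the set of infinite cyclic groups of the form $A_{e'}\cap A_{e''}$, where
$e'\in Y_e$ and $e''$ shares a vertex with $e'$. It depends only on the cylinder $Y_e$, and
$\J_{ge}=g\J_eg^{-1}$.

\begin{lemma}\label{l:J}
Each $\J_e$ is finite. There is an integer $M>0$ such that, for all $e$, each $J\in\J_e$ contains a
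unique element $z_J$ of height $M$, and $z_J\in A_e$.
\end{lemma}

\begin{proof}
The cylinder $Y_e$ is finite, and the edges at a vertex $p$ form finitely many $G_p$-orbits. So $\J_e$ is
finite by (T1) in the vertex groups. Each $J\in\J_e$ is flat by Lemma~\ref{l:flat}(1), so $\chi$ is
injective on it. It meets $A_e$ non-trivially because $A_{e'}$ is commensurable with $A_e$. There are
finitely many orbits of edges, so we can take $M$ to be a common multiple of the heights of the
generators of all the groups $J\cap A_e$.
\end{proof}

The next lemma applies these facts along a geodesic in $T$. The geodesic may be arbitrarily long, so we
cannot afford to lose a constant factor at each vertex. We avoid this by using the estimate from
Lemma~\ref{l:local} at no more than two of its vertices.

\begin{lemma}\label{l:elliptic pair}
If $A$ and $B$ are abelian flat subgroups that each fix a vertex of $T$, then $(A,B)$ satisfies
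{\rm(T1)} and {\rm(T2)}.
\end{lemma}

\begin{proof}
Suppose $A$ fixes $p$. For each coset $gA$, attach a new edge to $T$ at $gp$, with its other end a new
vertex of valence one. Do the same for $B$. The result is a flat splitting, and the new vertex groups are
tame by Proposition~\ref{p:periodic}. Choosing $\Omega$ suitably, we may therefore assume that
$A=G_e=A_e$ and $B=G_f=A_f$ for edges $e$ and $f$ of $\Omega$.

Let $h=agb$ and $D=A\cap gBg^{-1}$. We shall show that $D$ belongs to a finite list, and find $y\in D$
with $|ay|=O(n)$. This suffices, because $h=(ay)\,g\,(g^{-1}y^{-1}gb)$.

Let $e=e_0,e_1,\dots,e_m=gf$ be the edges of the geodesic from $e$ to $gf$, and put
$J_i=A_{e_{i-1}}\cap A_{e_i}$ for $1\le i\le m$. Elements of $D$ fix every $e_i$, so
\begin{equation}\label{e:squares}
\text{the square of each element of $D$ lies in every $J_i$.}
\end{equation}
We have $1,a^{-1}\in X_e$ and $g,gb\in X_{gf}$. Moreover $d(1,g)\le n$ and $d(a^{-1},gb)=|h|\le n$. By
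(X2), both $1$ and $a^{-1}$ lie within distance $n$ of every $X_{e_i}$. So Lemma~\ref{l:local} provides
elements
\begin{equation}\label{e:yi}
y_i\in J_i \quad\text{with}\quad |ay_i|=O(n) \qquad (1\le i\le m),
\end{equation}
where the implied constant is independent of $i$ and $m$.

\case{1} Some $J_i$ is trivial.

Then $D=1$ by \eqref{e:squares}, and $|a|=O(n)$ by \eqref{e:yi}.

\case{2} Every $J_i$ has rank two. (This includes the case $m=0$.)

Then $gf$ lies in the finite set $Y_e$. So $D=A_e\cap A_{gf}$ is one of finitely many subgroups of finite
index in $A$, and we can choose $y\in D$ with $|ay|$ bounded.

\case{3} No $J_i$ is trivial, and the set $I$ of indices $j$ for which $J_j$ is cyclic is non-empty.

For $j\in I$ we have $J_j\in\J_{e_{j-1}}\cap\J_{e_j}$; write $z_j$ for $z_{J_j}$. For $i\notin I$ the edges
$e_{i-1}$ and $e_i$ have the same cylinder, so $\J_{e_{i-1}}=\J_{e_i}$.

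For $j\in I$, choose $x_j\in X_{e_j}$ with $|x_j|\le n$. Since $x_j^{-1}e_j$ is an edge of $\Omega$, the
groups $x_j^{-1}Jx_j$ with $J\in\J_{e_j}$ belong to a fixed finite list. Write $y_j=z_j^{k_j}y_j'$ with
$y_j'\in J_j$ and $0\le\chi(y_j')<M$. Then $x_j^{-1}y_j'x_j$ lies in a fixed finite set, so
$|y_j'|=O(n)$. By \eqref{e:yi},
\begin{equation}\label{e:zj}
|az_j^{k_j}| \ = \ O(n) \qquad (j\in I).
\end{equation}

\case{3a} The elements $z_j$ are all equal, say to $z$.

For the least $j\in I$ we have $J_j\in\J_e$, and for the greatest we have $J_j\in\J_{gf}$. So
$z\in A_e\cap A_{gf}=D$ by Lemma~\ref{l:J}, and \eqref{e:zj} provides $y$. The group $D$ is cyclic by
\eqref{e:squares}, and it contains one of the finitely many elements $z_J$ with $J\in\J_e$. So it belongs
to a finite list.

\case{3b} There are consecutive members $j<j'$ of $I$ with $z_j\neq z_{j'}$.

Both $J_j$ and $J_{j'}$ belong to $\J_{e_j}$. Thus $z_j$ and $z_{j'}$ are distinct elements of the same
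non-zero height in the free abelian group $A_{e_j}$, and so they are linearly independent. Hence
$J_j\cap J_{j'}=1$, and $D=1$ by \eqref{e:squares}.

The pair $\zeta=x_j^{-1}z_jx_j$, $\zeta'=x_j^{-1}z_{j'}x_j$ belongs to a fixed finite list. By
\eqref{e:zj},
\[
\bigl|\zeta^{-k_j}\zeta'^{\,k_{j'}}\bigr| \ \le \ 2|x_j|+\bigl|(az_j^{k_j})^{-1}(az_{j'}^{k_{j'}})\bigr|
\ = \ O(n).
\]
As $\langle\zeta,\zeta'\rangle\cong\Z^2$ is undistorted, $|k_j|=O(n)$. It follows that
$|z_j^{k_j}|=|x_j\zeta^{k_j}x_j^{-1}|=O(n)$, and then $|a|=O(n)$ by \eqref{e:zj}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tame}]
Let $A$ and $B$ be arbitrary abelian flat subgroups. If $A$ fixes a vertex, call that vertex $\alpha$ and
put $A_0=A$ and $a_1=1$. Otherwise $A$ acts by translations on a line $\alpha\subseteq T$, and
$A=A_0\times\langle a_1\rangle$, where $A_0$ is the kernel of this action and $a_1$ is hyperbolic with axis
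$\alpha$. In this case $A_0\cap H=1$ by Lemma~\ref{l:acyl}. Either way, $A_0$ is the set of elliptic
elements of $A$, it fixes a vertex, and it is trivial or flat. Define $\beta$, $B_0$ and $b_1$ from $B$ in
the same way. Let $\Sigma$ be the set of $g$ such that $\alpha$ and $g\beta$ are the same line.

If $g_0\in\Sigma$, then $\Sigma=Sg_0$, where $S$ is the stabilizer of $\alpha$. By Lemma~\ref{l:acyl}, the
torsion-free group $S\cap H$ acts faithfully on $\alpha$, so it is cyclic or trivial. Thus $S$ is a flat
subgroup containing $A$ and $g_0Bg_0^{-1}$, and Lemma~\ref{l:inflat} deals with all $g\in\Sigma$.

Suppose $g\notin\Sigma$. A hyperbolic element of $A\cap gBg^{-1}$ would have axis $\alpha=g\beta$. So
$A\cap gBg^{-1}=A_0\cap gB_0g^{-1}$, and (T1) follows from Lemma~\ref{l:elliptic pair}.

Let $\lambda$ be the sum of the translation lengths of $a_1$ and $b_1$. Then $\alpha\cap g\beta$ has length
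less than $K+2\lambda$. For otherwise the commutator of $a_1$ and $gb_1g^{-1}$, which lies in $H$, would fix
$K$ edges. These two elements would then commute and have the same axis. Consequently, if
$\pi:T\to\alpha$ is nearest-point projection, $\pi(g\beta)$ has bounded diameter.

Let $h=agb$ and fix a vertex $q$ of $\beta$. The points $\pi(gq)\in\pi(g\beta)$ and
$\pi(hq)\in\pi(ag\beta)=a\pi(g\beta)$ are at distance $O(n)$. So $a$ translates $\alpha$ by $O(n)$, and we
can write $a=a_1^ka_0$ with $a_0\in A_0$ and $|k|=O(n)$. The same argument applied to
$h^{-1}=b^{-1}g^{-1}a^{-1}$ gives $b=b_0b_1^l$ with $b_0\in B_0$ and $|l|=O(n)$. If $A_0$ or $B_0$ is
trivial, we are done. Otherwise $a_1^{-k}hb_1^{-l}$ is an element of $A_0gB_0$ of length $O(n)$, and (T2)
follows from Lemma~\ref{l:elliptic pair}.
\end{proof}

\section{Finding conjugators in a flat splitting}\label{s:conj}

Here $G$ is a tame suspension with a flat splitting $T$. We keep the notation $o$, $\Omega$, $R$, $K$ of
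Section~\ref{s:split}. Let $u$ and $v$ be words and put $n=\ell(u)+\ell(v)$. The two lemmas below are
quantitative forms of the two cases of Collins' Lemma.

\begin{lemma}\label{l:hyp}
If $u\sim v$ and $u$ is hyperbolic on $T$, then there is a conjugator from $u$ to $v$ of the form
$u_1\,a\,r^{-1}v_1^{-1}$, where $u_1$ and $v_1$ are prefixes of $u$ and $v$, $r\in R$, and $a$ is an element
of length $O(n)$ in $A_e$ for some edge $e$ of $\Omega$.
\end{lemma}

\begin{proof}
Suppose $uw=wv$, so $w$ takes the axis of $v$ to the axis of $u$. Choose an edge $f$ of the axis of $v$ that
lies in $[o,vo]$. The segment $[o,uo]$ contains a fundamental domain for the action of $\langle u\rangle$ on
its axis. So, after replacing $w$ by some $u^jw$, the edge $wf$ lies in $[o,uo]$.

By (X2) there are prefixes $u_1\in X_{wf}$ and $v_1\in X_f$. Then $e=u_1^{-1}wf$ is an edge of $\Omega$, and
by (X1) there is $r\in R$ with $x=u_1^{-1}wv_1r\in A_e$. Put
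\[
U=u_1^{-1}uu_1, \qquad V=(v_1r)^{-1}v(v_1r).
\]
These have length $O(n)$, the edge $e$ lies on the axis of $U$, and $V=x^{-1}Ux$.

In particular $V^K\in A_eU^KA_e$. By (T2) there are $a,b\in A_e$ with $|a|=O(n)$ and
\[
x^{-1}U^Kx \ = \ V^K \ = \ a^{-1}U^Kb.
\]
The element $y=ax^{-1}=U^K(bx^{-1})U^{-K}$ fixes $e$ and $U^Ke$, and hence all the edges between them. So
$y^{-1}U^{-1}yU$ fixes the $K$ edges $e,Ue,\dots,U^{K-1}e$. This commutator lies in $H$, so it is trivial by
Lemma~\ref{l:acyl}. Therefore $a=yx$ satisfies $a^{-1}Ua=V$, and $u_1ar^{-1}v_1^{-1}$ is a conjugator from
$u$ to $v$.
\end{proof}

If $u$ is elliptic, then it fixes a vertex of $[o,uo]$. So by (X2) there is a prefix $u_1$ of $u$ such that
$u_1^{-1}uu_1$ fixes a vertex of $\Omega$. It remains to compare elements of this kind.

Say that $y$ is \emph{linked} to $y'$ if, for some vertex $p$ of $\Omega$ and some $r\in R$, the elements $y$
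and $r^{-1}y'r$ lie in $G_p$ and are conjugate in $G_p$.

\begin{lemma}\label{l:ell}
Suppose $U$ and $V$ are conjugate in $G$ and each fixes a vertex of $\Omega$. Then there is a sequence
$U=y_0,y_1,\dots,y_m,y_{m+1}=V$, with $m$ bounded, in which each term is linked to the next. Each of
$y_1,\dots,y_m$ fixes an edge of $\Omega$ and has length $O(|U|)$.
\end{lemma}

\begin{proof}
Choose one edge of $\Omega$ from each orbit. For each chosen edge $f$, use Lemma~\ref{l:classes} to choose
representatives, of length $O(|U|)$, for the $G_f$-conjugacy classes of those elements of $G_f$ that are
conjugate to $U$ in $G$. The total number $L$ of pairs consisting of a chosen edge and one of its
representatives is bounded.

Let $U$ fix $p\in\Omega$ and $V$ fix $q\in\Omega$. Among all $w$ with $Uw=wV$, choose one that minimizes the
distance $m$ from $p$ to $wq$. Let $p=p_0,\dots,p_m=wq$ be the vertices of $[p,wq]$ and $e_1,\dots,e_m$ its
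edges. All are fixed by $U$. Write $e_i=g_if_i$ with $f_i$ a chosen edge. Adjusting $g_i$ within
$g_iG_{f_i}$, we arrange that $y_i=g_i^{-1}Ug_i$ is one of the representatives for $f_i$.

Suppose $(f_i,y_i)=(f_j,y_j)$ with $i<j$. Then $c=g_ig_j^{-1}$ commutes with $U$ and takes $e_j$ to $e_i$. So
$cw$ is a conjugator from $U$ to $V$, and the distance from $p$ to $cwq$ is at most $(i-1)+1+(m-j)<m$. This
contradicts the choice of $w$. Hence $m\le L$.

Put $g_0=1$ and $g_{m+1}=w$. For $0\le i\le m$, both $g_i$ and $g_{i+1}$ lie in $X_{p_i}$. By (X1) there is
$r\in R$ such that $x=g_i^{-1}g_{i+1}r$ fixes the vertex $g_i^{-1}p_i$ of $\Omega$. This vertex is also fixed
by $y_i$, and $x^{-1}y_ix=r^{-1}y_{i+1}r$. So $y_i$ is linked to $y_{i+1}$.
\end{proof}

\section{Completing our proof of Theorem~\ref{t:CL}}\label{s:CL}

We show by induction on depth that a suspension $G$ of finite depth is tame and satisfies
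$\CL_G(n)\preceq n$. Proposition~\ref{p:periodic} is the case of depth $0$. Otherwise $G$ has a flat
splitting whose vertex groups have both properties, and $G$ is tame by Proposition~\ref{p:tame}.

Let $u\sim v$ have total length $n$. If they are hyperbolic on the tree, then Lemma~\ref{l:hyp} gives a
conjugator of length $O(n)$. If they are elliptic, conjugate them by prefixes to elements $U$ and $V$ that fix
vertices of $\Omega$, and take the sequence $y_0,\dots,y_{m+1}$ of Lemma~\ref{l:ell}. For each $i$, the
elements $y_i$ and $r^{-1}y_{i+1}r$ are conjugate in some $G_p$, and they have length $O(n)$ there by
Lemma~\ref{l:rewrite}. By induction there is a conjugator of length $O(n)$ from $y_i$ to $y_{i+1}$. Since $m$
is bounded, multiplying these gives a conjugator of length $O(n)$ from $u$ to $v$. This completes the
induction.

Now let $G$ be any suspension. The peripheral subgroups given by Theorem~\ref{t:relhyp}(1) are polynomially
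growing by Lemma~\ref{l:inherit}, so they have finite depth by Proposition~\ref{p:hierarchy}. Hence
$\CL_G(n)\preceq n$ by Theorem~\ref{t:relhyp}(2).

The lower bound is an instance of a general dichotomy \cite{GMO}; we recall the argument. If the centralizer of
every generator has finite index, then so does the centre. By Schur's theorem $[G,G]$ is then finite, hence
trivial, and $G$ is $\Z$ or $\Z^2$. Otherwise some $u$ has a centralizer $Z$ of infinite index. For each $n$
there is then a coset $Zw$ whose shortest element $w$ has length $n$. The conjugators from $u$ to $w^{-1}uw$
are the elements of $Zw$, so $\CL_G(2n+2|u|)\ge n$. \qed

\section{The algorithm: completing our proof of Theorem~\ref{t:CP}}\label{s:alg}

We first describe an algorithm for a suspension $G$ of finite depth. It decides conjugacy and returns a
conjugator of linear length when there is one. In depth $0$ it is given by Proposition~\ref{p:periodic}.
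Otherwise we fix a flat splitting and assume that the vertex groups already have such algorithms. By
Section~\ref{s:CL}, $G$ is tame, so the lemmas of Section~\ref{s:conj} apply. Let $\omega$ be as in
Lemma~\ref{l:WP}.

\medskip
\noindent\textbf{Input:} Words $u$ and $v$ of total length $n$.

\step{1}
List the $O(n^4)$ words $u_1ar^{-1}v_1^{-1}$ allowed by Lemma~\ref{l:hyp}, writing each $a$ in the form
$c^is^j$. Test whether each is a conjugator from $u$ to $v$. If one is, output it and stop.

Time required: $O(n^{\omega+4})$.

\step{2}
Use Lemma~\ref{l:rewrite} to look for prefixes $u_1$ and $v_1$ such that $U=u_1^{-1}uu_1$ and
$V=v_1^{-1}vv_1$ each fix a vertex of $\Omega$, and keep one such pair. If there is none, then $u$ or $v$ is
hyperbolic. In that case report that $u\not\sim v$, which is correct by Lemma~\ref{l:hyp} because Step~1
found no conjugator.

Time required: $O(n^{\omega+5})$.

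\step{3}
Form a list $\mathcal N$ consisting of $U$, $V$, and the elements $c^is^j$ of the stabilizers of edges of
$\Omega$ that have height $\chi(u)$ and satisfy $|i|=O(n)$, with the constant supplied by Lemmas~\ref{l:ell}
and \ref{l:flat}(2). The height determines $j$. So $\mathcal N$ has $O(n)$ entries, and a bounded number if the
edge groups are cyclic.

For each ordered pair $y,y'\in\mathcal N$, each vertex $p$ of $\Omega$ and each $r\in R$, apply
Lemma~\ref{l:rewrite} to $y$ and $r^{-1}y'r$. If both lie in $G_p$, run the algorithm for $G_p$ on the
rewritten words. This determines whether $y$ is linked to $y'$ and, if so, gives a conjugator of length $O(n)$.

Time required: $O(|\mathcal N|^2n^{\omega+4})$, together with $O(|\mathcal N|^2)$ calls to the algorithms for
the vertex groups on inputs of length $O(n)$.

\step{4}
Find a shortest chain of links in $\mathcal N$ from $U$ to $V$. If there is none, then $u\not\sim v$ by
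Lemma~\ref{l:ell}. If there is one, then $u\sim v$, and by the same lemma the chain has bounded length. Let $W$
be the product of the conjugators along it and output $u_1Wv_1^{-1}$, which has length $O(n)$.

Time required: $O(n^2)$.

\medskip
\noindent\textbf{Overall time required:}
By induction on depth, the running time is polynomial. If the fibre is free, then
Proposition~\ref{p:hierarchy} lets us use cyclic edge groups throughout. Step~3 then makes a bounded number of
recursive calls, on inputs of linear length. So the running time is $O(n^{\omega+5})$ whatever the depth, where
$\omega$ is the absolute constant of Lemma~\ref{l:WP}.

For an arbitrary suspension, this algorithm and Lemma~\ref{l:WP} apply to the peripheral subgroups of
Theorem~\ref{t:relhyp}(1). Theorem~\ref{t:relhyp}(3) then gives polynomial-time solutions for $G$. If $H$ is
free, so are the fibres of the peripheral subgroups, and we may take $d=\omega+8$. \qed

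\section{Consequences and limitations}\label{s:last}

\begin{proof}[Proof of Corollary~\ref{c:infinite}]
By a theorem of Linton \cite{Lin}, $G$ is a retract of a group $G'=F\rtimes\Z$ with $F$ free of finite rank. If
$u,v\in G$ and $w\in G'$ is a conjugator from $u$ to $v$, then so is the image of $w$ under the retraction. The
inclusion and the retraction can be evaluated letter by letter, and they increase lengths by at most a constant
factor. Now apply Theorems~\ref{t:CL} and \ref{t:CP} to $G'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:twisted}]
We use the standard translations into $G=H\rtimes_\varphi\Z$, as in \cite{BMMV}. A conjugator from $tg$ to $th$
can be multiplied by a power of $tg$ so as to lie in $H$, and $x^{-1}(tg)x=t\,\varphi(x)^{-1}gx$ for $x\in H$. So
the first question asks whether $tg\sim th$ in $G$. Also, $t^kx$ is a conjugator from $g$ to $h$ if and only if
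$x^{-1}\varphi^k(g)x=h$. So the second asks whether $g\sim h$ in $G$. Theorem~\ref{t:CP} answers both, and
Theorem~\ref{t:CL} bounds $k$, which is the height of a conjugator.
\end{proof}

The fibre in Theorem~\ref{t:CL} cannot be an arbitrary torsion-free group: the groups $\Z^m\rtimes\Z$ include
examples whose conjugator length is polynomial of any given degree \cite{BR}. Nor can the quotient $\Z$ be
replaced by a free group, since there are free-by-free groups with unsolvable conjugacy problem \cite{Mil}.

We have not treated hyperbolic fibres with torsion. That would require a version of Theorem~\ref{t:relhyp}(1)
for such groups, and changes to the arguments that use Lemma~\ref{l:acyl}. Our algorithms are for a fixed group,
and we have not tried to find the least value of $d$.

\end{document}
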